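\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[headings]{fullpage}
\usepackage[T1]{fontenc}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\rH}{H}
\DeclareMathOperator{\pr}{pr}
\newcommand{\bF}{\mathbb F}
\newcommand{\bP}{\mathbb P}
\newcommand{\bC}{\mathbb C}
\newcommand{\dO}{\mathcal O}
\newcommand{\fo}{\mathfrak o}
\newcommand{\cL}{\mathscr L}
\newcommand{\cW}{\mathscr W}
\newcommand{\cY}{\mathscr Y}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{thmABC}{Theorem}
\renewcommand{\thethmABC}{\Alph{thmABC}}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Simple lattices with prescribed local structure]{Simple lattices in products of trees with prescribed local structure and non-smoothable surfaces}
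\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quotation}
\noindent\small{\bf Abstract} --- We show that two finite primitive permutation groups are the local actions of a simple cocompact lattice in a product of two trees if and only if neither of them is regular. In particular, simple cocompact lattices exist for all pairs of valencies at least $3$. They can be chosen torsion free and of arbitrarily large injectivity radius. We also decide which products of two locally primitive Burger--Mozes universal groups contain a cocompact lattice with dense projections.

For the local action $\PGL_2(\bF_q)$ the lattices yield projective surfaces that look locally like the special fibres of the quaternionic surfaces of Stix and Vdovina, but have trivial \'etale fundamental group and admit no smoothing.
\end{quotation}

\setcounter{tocdepth}{1}{\scriptsize\tableofcontents}

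\section{Introduction}

This paper asks how much of a lattice in a product of two trees can be seen near a vertex. Irreducible lattices range from arithmetic groups, which are linear and have many finite quotients, to infinite simple groups. We construct lattices of the second kind such that
\begin{enumerate}
\item[(i)] the valencies of the two trees are arbitrary, down to $3$,
\item[(ii)] the permutation groups induced on the edges at a vertex, the \emph{local actions}, are any two non-regular primitive groups, and
\item[(iii)] the quotient square complex has no short essential loops, although it has no non-trivial finite cover.
\end{enumerate}

\smallskip

Let $T_d$ be the regular tree of valency $d$. Wise \cite{wise} and Burger and Mozes \cite{bm:lattices} found cocompact lattices in $\Aut(T_{d_1})\times\Aut(T_{d_2})$ that are not residually finite. Burger and Mozes went on to construct simple ones, with alternating local actions of large even degree. Rattaggi \cite{rattaggi} lowered the valencies. Radu \cite{radu} reached $(2n,2n+1)$ and $(6,4n)$ for $n\geq2$, and Lazarovich, Levcovitz and Margolis \cite{llm} showed that simple examples are abundant in large valency. See \cite{caprace} for a survey, and \cite{amirlazarovich} for a recent extension to Davis complexes. The simple cocompact lattices in products of trees that we know from the literature all have $2$-transitive local actions, and none acts on $T_3\times T_3$.

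On the arithmetic side, Stix and Vdovina \cite{sv} constructed quaternionic lattices over $\bF_q(t)$ acting on $T_{q+1}\times T_{q+1}$. They computed the local actions to be $\PSL_2(\bF_q)$ or $\PGL_2(\bF_q)$, and they turned the quotient square complexes into smooth surfaces by non-archimedean uniformization. One would like to know whether such a small local action already forces some arithmetic behaviour, and whether other complexes with this local structure give surfaces too.

\smallskip

Our construction starts from two finite graphs $X_1,X_2$. We label each oriented edge $f$ of $X_1$ by an automorphism $\beta_f$ of $X_2$, and each oriented edge $e$ of $X_2$ by an automorphism $\alpha_e$ of $X_1$. A step along an edge in one coordinate of $X_1\times X_2$ is made to apply the label of that edge to the other coordinate. Provided that
\begin{equation}\tag{$\star$}\label{eq:star}
\alpha_e f=f\quad\text{ or }\quad\beta_f e=e\qquad\text{for all } f \text{ and } e,
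\end{equation}
the result is again a square complex covered by a product of trees. We will take large symmetric graphs and only a few non-trivial labels.

Call a finite permutation group \emph{admissible} if it is transitive of degree at least $3$, its point stabilizers are pairwise distinct, and some two of them generate it. A non-regular primitive group is admissible, since its point stabilizers are maximal and not normal.

\begin{thmABC}[see Theorem~\ref{thm:simple} and Proposition~\ref{prop:obstruction}]\label{thm:A}
Let $F_1,F_2$ be admissible groups of degrees $d_1,d_2$, and let $R\geq1$. There is a torsion free simple cocompact lattice
\[
\Gamma\subset\Aut(T_{d_1})\times\Aut(T_{d_2})
\]
with local action $F_i$ at every vertex of $T_{d_i}$, such that every non-trivial element of $\Gamma$ moves every vertex of $T_{d_1}\times T_{d_2}$ by more than $R$.

Conversely, if a transitive group is the local action at all vertices of one factor for some simple cocompact lattice, then its point stabilizers are pairwise distinct and together generate it.
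\end{thmABC}

For primitive groups this is a complete answer: only the cyclic groups of prime order are excluded. Each admissible pair occurs for infinitely many commensurability classes of simple lattices. This includes $(\Sym(3),\Sym(3))$ on $T_3\times T_3$ and all the local structures found in \cite{sv}. The proof uses neither a computer nor the classification of finite simple groups.

\smallskip

Burger, Mozes and Zimmer \cite{bmz} asked which groups occur as the closures of the projections of a cocompact lattice. The basic candidates are the simple universal groups $U(F)^+$ of \cite{bm:local}. Pairs of them were realized in \cite{bm:lattices} and \cite{rattaggi}, for instance with $F$ alternating or the Mathieu group $M_{12}$.

\begin{thmABC}[see Theorem~\ref{thm:dense}]\label{thm:B}
Let $F_1,F_2$ be admissible. The group $U(F_1)^+\times U(F_2)^+$ contains a cocompact lattice with dense projections if and only if the point stabilizers of $F_1$ and $F_2$ are perfect. In that case it contains simple such lattices.
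\end{thmABC}

We apply Theorem~\ref{thm:A} to algebraic surfaces. Let $k$ be a field and let $\Omega\subseteq\bP^1(k)$ be a finite set on which a subgroup of $\PGL_2(k)$ acts as an admissible group. The main examples are $\Omega=\bP^1(\bF_q)$, as in \cite{sv}, and $\Omega=\{0,1,\infty\}$ over any field.

\begin{thmABC}[see Theorem~\ref{thm:surface}]\label{thm:C}
There are infinitely many connected projective surfaces $W$ over $k$, glued from copies of $\bP^1\times\bP^1$ along the lines $\Omega\times\bP^1$ and $\bP^1\times\Omega$, with ample canonical sheaf, with $K_W^2=8\chi(\dO_W)$, and with trivial geometric \'etale fundamental group. They admit no smoothing. For $k=\bC$ the group $\pi_1(W(\bC))$ is infinite and simple.
\end{thmABC}

Three things are not achieved here. Our lattices are far from transitive on vertices. We do not decide the case of imprimitive groups that are generated by their point stabilizers but not by two of them. And Theorem~\ref{thm:C} produces no fake quadric, so it does not touch Hirzebruch's question about simply connected fake quadrics, which is recalled in \cite{sv}. A fake quadric with finite fundamental group was recently found by Borisov and Rito \cite{borisovrito}.

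\smallskip

The plan of combining failure of residual finiteness with a normal subgroup theorem is due to Burger and Mozes, and we use the theorem in the form proved by Bader and Shalom \cite{badershalom}. Condition \eqref{eq:star} is related to the defining relations of Scott's mock reflection groups \cite{scott}. What is new is the twisted product of finite graphs and the control of its projections in Proposition~\ref{prop:flexible}, which replaces the local-to-global theorems for $2$-transitive groups of \cite{bm:local}.

\subsection{Outline of paper}
Section~\S\ref{sec:prelim} introduces flexible groups of tree automorphisms, prepares criteria for simplicity and for failure of residual finiteness, and proves the converse part of Theorem~\ref{thm:A}. Section~\S\ref{sec:construction} constructs the twisted product and the lattice. In Section~\S\ref{sec:geometry} we bound the injectivity radius and show that the projections are flexible. Theorems~\ref{thm:A} and~\ref{thm:B} are proved in Section~\S\ref{sec:group}, and Theorem~\ref{thm:C} in Section~\S\ref{sec:surface}.

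\subsection{Notation, terminology}
An oriented edge $e$ has origin $o(e)$, terminus $t(e)$ and reverse $\bar e$. The \emph{star} $E(x)$ is the set of oriented edges with origin $x$. Trees have valency at least $3$. Distances are measured in the $1$-skeleton. The following notation is used in several sections.

\medskip
\begin{tabular}{l@{\quad}l}
$F\subseteq\Sym(\Omega)$, $F_a$ & a transitive group of degree $d$, and the stabilizer of $a\in\Omega$\\
$X_i$, $P_i$ & a finite graph and a group acting on it\\
$\alpha_e$, $\beta_f$ & the labels of the edges of $X_2$ and of $X_1$\\
$Z$ & the twisted product of $X_1$ and $X_2$\\
$D_i\cup D_i'$ & the edges of $X_i$ with non-trivial label\\
$\Pi_i=\langle\sigma_i,\sigma_i'\rangle$, $O_i$ & an abelian subgroup of $P_i$, and the set $\Pi_i(D_i\cup D_i')$\\
$\Lambda$, $\Gamma$ & the group $\pi_1(Z)$ and its simple subgroup of finite index
\end{tabular}

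\section{Preliminaries on groups acting on products of trees}\label{sec:prelim}

\subsection{Flexible groups}
Let $F\subseteq\Sym(\Omega)$ be admissible of degree $d$. An \textbf{$F$-structure} on a $d$-regular graph assigns to each vertex $x$ an $F$-orbit of bijections $E(x)\to\Omega$. It determines a \textbf{local group} $F(x)\subseteq\Sym(E(x))$ isomorphic to $F$.

Fix an $F$-structure on $T=T_d$. Let $U(F)^+$ be the group of automorphisms that preserve it and the two types of vertices. As $F$ is transitive, the bijections can be chosen one vertex at a time so that $e$ and $\bar e$ always have the same image. Hence $U(F)^+$ is the group of \cite[\S3.2]{bm:local}.

\begin{defi}
A subgroup $G\subseteq U(F)^+$ is \textbf{flexible} if the following holds for all $k\geq1$.
\begin{enumerate}
\item[$(\mathrm{Fl}_k)$] For every geodesic segment $x_0,\dots,x_k$ and every $s\in F(x_k)$ fixing the edge towards $x_{k-1}$, some element of $G$ fixes $E(x_0),\dots,E(x_{k-1})$ pointwise and acts on $E(x_k)$ by $s$.
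\end{enumerate}
\end{defi}

The point stabilizers generate $F$. So a flexible group has local action $F(x)$ at every vertex $x$, and it is transitive on unoriented edges. Its vertex stabilizers are infinite, because the pointwise stabilizers of the initial segments of a ray decrease strictly. The next proof is a variant of the commutator argument of Tits \cite{tits}.

\begin{lem}\label{lem:normal}
A non-trivial normal subgroup $N$ of a flexible group $G$ is flexible.
\end{lem}
\begin{proof}
The group $G$ preserves no proper subtree and no end. A group of elliptic automorphisms fixes a vertex or a unique end, so $N$ contains a hyperbolic element. Its axis can be moved by $G$ into any given half-tree.

Let $x_0,\dots,x_k$ and $s$ be given. Choose hyperbolic elements of $N$ with axes in half-trees beyond $x_0$ and beyond $x_k$. Their product is hyperbolic, and its axis contains the bridge between the two axes. Hence some $m\in N$ translates along a line through $x_0,\dots,x_k$, in this direction.

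Apply flexibility of $G$ to the segment from $m^{-1}x_0$ to $x_k$ and to $s$, and call the resulting element $u$. Then $mu^{-1}m^{-1}$ fixes $E(x_0),\dots,E(x_k)$ pointwise. Therefore $umu^{-1}m^{-1}\in N$ acts on these stars as $u$ does.
\end{proof}

\begin{lem}\label{lem:perfect}
If $F_a$ is perfect, then a flexible group $G$ is dense in $U(F)^+$.
\end{lem}
\begin{proof}
For a finite subtree $\Theta$ with a leaf $x$, let $G(\Theta,x)\subseteq G$ be the pointwise stabilizer of the stars of all vertices of $\Theta$ other than $x$. We claim that $G(\Theta,x)$ induces on $E(x)$ a full point stabilizer of $F(x)$.

If $\Theta$ is a segment, this is flexibility. Otherwise $\Theta$ has two further leaves $y,y'$. The groups $G(\Theta-y,x)$ and $G(\Theta-y',x)$ both fix $\Theta$ pointwise, so their commutator lies in $G(\Theta,x)$. By induction on $\Theta$ this commutator induces $[F_a,F_a]=F_a$, which proves the claim.

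An element of $U(F)^+$ agrees on one star with an element of $G$. By the claim the agreement can be extended to any finite subtree, one star at a time.
\end{proof}

\subsection{A criterion for simplicity}
We use the following case of the normal subgroup theorem.

\begin{thm}[Bader--Shalom {\cite[Theorem 1.1]{badershalom}}]\label{thm:BS}
Let $G_1,G_2$ be non-discrete, compactly generated, totally disconnected locally compact groups in which every non-trivial closed normal subgroup is cocompact. Let $\Lambda\subset G_1\times G_2$ be a cocompact lattice with dense projections. Then every non-trivial normal subgroup of $\Lambda$ has finite index.
\end{thm}

\begin{prop}\label{prop:criterion}
Let $\Lambda\subset U(F_1)^+\times U(F_2)^+$ be a cocompact lattice that has flexible projections and is not residually finite. Then the intersection $\Gamma$ of its subgroups of finite index is simple, has finite index, and has flexible projections.
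\end{prop}
\begin{proof}
The closure of a flexible group is flexible, non-discrete and compactly generated. By Lemma~\ref{lem:normal} its non-trivial closed normal subgroups are transitive on edges, hence cocompact. So Theorem~\ref{thm:BS} applies to $\Lambda$, and $\Gamma\neq1$ has finite index.

By Lemma~\ref{lem:normal} the projections of $\Gamma$ are flexible, so Theorem~\ref{thm:BS} applies to $\Gamma$ as well. Since $\Gamma$ has no proper subgroup of finite index, it is simple.
\end{proof}

\subsection{A criterion for failure of residual finiteness}
Let $H=AB$ be a product of two subgroups with $A\cap B=1$. For $a\in A$ and $b\in B$ there are unique $a'\in A$ and $b'\in B$ with
\begin{equation}\label{eq:rectangle}
ab'=ba',
\end{equation}
and $a^b:=a'$ defines a right action of $B$ on the set $A$. The next lemma is a form of the criterion of \cite[\S2.1]{bm:lattices}. Its proof follows an argument of Caprace, Kropholler, Reid and Wilson \cite{ckrw}.

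\begin{lem}\label{lem:nonRF}
Let $A$ and $B$ be finitely generated, and let $A$ be free non-abelian. Assume that
\begin{enumerate}
\item[(i)] the orbits of $B$ on $A$ are finite, but of unbounded size, and
\item[(ii)] some $n\neq1$ in $A$ commutes with a subgroup of finite index of $B$.
\end{enumerate}
Then $H$ is not residually finite.
\end{lem}
\begin{proof}
Let $\bar B$ be the closure of $B$ in the profinite topology of $H$. By \eqref{eq:rectangle} the stabilizer of $a$ in $B$ lies in $aBa^{-1}$. Let $h$ run through a finite symmetric generating set of $H$ contained in $A\cup B$. By (i) the closed subgroup $\bar B\cap\bigcap_h h\bar Bh^{-1}$ has finite index in $\bar B$. It therefore contains $M=\bar B\cap H_0$ for some normal subgroup $H_0\subseteq H$ of finite index. Then $h^{-1}Mh\subseteq\bar B\cap H_0=M$ for all $h$, so $M$ is normal in $H$.

Suppose that $H$ is residually finite. Then the centralizer of $n$ is closed, so it contains a subgroup of finite index of $\bar B$. Hence $M\cap A$ is a virtually cyclic normal subgroup of $A$, and so is trivial. It follows that $\bar B\cap A$ is finite, hence trivial.

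For $b\in M\cap B$ and $a\in A$ equation \eqref{eq:rectangle} gives
\[
a^{-1}a'=(a^{-1}b^{-1}a)\,b'\in\bar B\cap A=1.
\]
Thus the subgroup $M\cap B$ of finite index in $B$ acts trivially on $A$, contradicting (i).
\end{proof}

\subsection{Local obstructions}

\begin{prop}\label{prop:obstruction}
Let $\Gamma\subset\Aut(T_{d_1})\times\Aut(T_{d_2})$ be a simple cocompact lattice whose local action at every vertex of $T_{d_1}$ is the transitive group $F$. Then the point stabilizers of $F$ are pairwise distinct and generate $F$.
\end{prop}
\begin{proof}
Being simple, $\Gamma$ preserves types and acts faithfully on each tree. For an edge $e$ of $T_{d_1}$ with end points $x,y$ we have $\Gamma=\Gamma_x*_{\Gamma_e}\Gamma_y$. If $F^+$ is the subgroup generated by the point stabilizers, then $\Gamma$ maps onto $F/F^+*F/F^+$. Hence $F^+=F$.

Suppose that two point stabilizers agree. Then each edge shares its stabilizer in $\Gamma$ with another edge at each of its end points. So infinitely many edges have stabilizer $\Gamma_e$, and $\Gamma_e$ has infinite index in its normalizer. But $\Gamma_e$ is a cocompact lattice in $\Aut(T_{d_2})$, and such a lattice has finite index in its normalizer, see \cite[\S6]{basskulkarni}.
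\end{proof}

\section{The twisted product}\label{sec:construction}

\subsection{The square complex}
For $i=1,2$ let $X_i$ be a finite connected bipartite graph with an $F_i$-structure. Let $P_i$ be a group of automorphisms preserving this structure and the types. To the oriented edges $f$ of $X_1$ and $e$ of $X_2$ we attach labels
\[
\beta_f\in P_2,\qquad\alpha_e\in P_1,\qquad\text{with}\quad\beta_{\bar f}=\beta_f^{-1},\quad\alpha_{\bar e}=\alpha_e^{-1},
\]
and we assume \eqref{eq:star}. An edge is called \textbf{marked} if its label is not $1$.

The \textbf{twisted product} $Z$ has as vertices the pairs $(x,y)$ of vertices of $X_1$ and $X_2$. Its horizontal and vertical edges are
\[
(f,y):\ (o(f),y)\longrightarrow(t(f),\beta_fy),\qquad (x,e):\ (x,o(e))\longrightarrow(\alpha_ex,t(e)),
\]
with reverses $(\bar f,\beta_fy)$ and $(\alpha_ex,\bar e)$. A pair $(f,e)$ describes a corner at $(o(f),o(e))$, that is, a horizontal and a vertical edge starting there.

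\begin{lem}\label{lem:square}
Put $f'=\alpha_ef$ and $e'=\beta_fe$. The edges $(f,o(e))$, $(o(f),e)$, $(f',t(e))$ and $(t(f),e')$ are the bottom, left, top and right side of a square. Its four corners are distinct, and each of them determines the same square.
\end{lem}
\begin{proof}
We first show
\begin{equation}\label{eq:compatible}
\alpha_{e'}f=f'\qquad\text{and}\qquad\beta_{f'}e=e'.
\end{equation}
The first equation is clear if $e'=e$. Otherwise $\beta_f$ moves both $e$ and $e'$, so by \eqref{eq:star} both $\alpha_e$ and $\alpha_{e'}$ fix $f$. The second equation follows by symmetry.

By \eqref{eq:compatible} the top and the right side both end in $(t(f'),t(e'))$. The bottom right corner is $(\bar f,e')$. It gives the same square because $\alpha_{e'}\bar f=\overline{f'}$ and $\beta_{\bar f}e'=e$. By symmetry so does the top left corner, and then so does the fourth one. The four vertices are distinguished by their types.
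\end{proof}

We attach all these squares. Every corner lies in exactly one square, so all links of $Z$ are complete bipartite. If $Z$ is connected, its universal cover is therefore $T_{d_1}\times T_{d_2}$, and $\Lambda=\pi_1(Z)$ is a torsion free cocompact lattice preserving the factors and the types, see \cite[\S1]{bm:lattices}.

\subsection{Transport}\label{sec:transport}
A horizontal or vertical path in $Z$ with given origin is determined by a path in $X_1$ or $X_2$, its \textbf{shadow}. For a path $b=e_1\cdots e_m$ in $X_2$ we put $\alpha(b)=\alpha_{e_m}\cdots\alpha_{e_1}$, and we define $\beta(a)$ for a path $a$ in $X_1$ likewise.

Consider a row of squares whose bottom has shadow $f_1\cdots f_k$ and whose left side has shadow $e$. By Lemma~\ref{lem:square} its top has shadow
\begin{equation}\label{eq:transport}
(\alpha_{e_1}f_1)\cdots(\alpha_{e_k}f_k),\qquad\text{where } e_1=e \text{ and } e_{j+1}=\beta_{f_j}e_j .
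\end{equation}
We call this \textbf{transport} along $e$. Columns of squares are described by the symmetric formula.

For a vertex $v$ of $T_{d_2}$, taking shadows in the row $T_{d_1}\times\{v\}$ gives a covering map
\[
p_v:T_{d_1}\to X_1 .
\]
For $\gamma\in\Lambda$ we have $p_v\circ\gamma=p_{\gamma^{-1}v}$. If the vertical path from $(\xi,v)$ to $(\xi,v')$ has shadow $b$, then
\begin{equation}\label{eq:rows}
p_{v'}=\alpha(b)\circ p_v\qquad\text{on the star } E(\xi).
\end{equation}
So the $F_1$-structure pulled back by $p_v$ is independent of $v$ and is $\Lambda$-invariant. The same holds for the other factor, and thus $\Lambda\subset U(F_1)^+\times U(F_2)^+$.

\subsection{The finite graphs}
To satisfy \eqref{eq:star} we need graphs whose symmetry group is generated by elements with many fixed edges.

\begin{prop}\label{prop:graph}
Let $F$ be admissible and let $n,L\geq1$. There is a finite connected bipartite graph $X$ of girth greater than $L$ with an $F$-structure, and a group $P$ of automorphisms preserving this structure and the types, such that the following holds.
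\begin{enumerate}
\item[(1)] $P$ has local action $F$ at every vertex. In particular it is transitive on unoriented edges.
\item[(2)] $P$ is generated by two subgroups $S=\langle\Sigma\rangle$ and $S'=\langle\Sigma'\rangle$ of order $(\#F_a)^2$.
\item[(3)] There are commuting elements $\sigma\in\Sigma$ and $\sigma'\in\Sigma'$ that fix a common vertex. We put $\Pi=\langle\sigma,\sigma'\rangle$.
\item[(4)] There are sets $D$ and $D'$ of $n$ edges each, with stabilizer $S$ and $S'$ respectively. Every element of $\Sigma'$ moves every edge of $D$ by more than $L$, and the same holds for $\Sigma$ and $D'$.
\item[(5)] The $\Pi$-orbits of these $2n$ edges are distinct. Their union $O$ consists of edges at mutual distance greater than $L$, and $X\setminus O$ is connected.
\end{enumerate}
\end{prop}
\begin{proof}
Let $K$ be the complete bipartite graph with edge set $\Omega\times\Omega$, with its obvious $F$-structure and its action of $F\times F$. Choose a characteristic subgroup $N\subseteq\pi_1(K)$ of finite index whose cover has girth greater than $L$. Let $r$ be a large prime not dividing $d\cdot(\pi_1(K):N)$, so that $N$ maps onto $M=\rH_1(K,\bF_r)$.

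Let $X\to K$ be the cover given by the kernel of $N\to M$, and let $P$ be the group of all lifts of elements of $F\times F$. The stabilizers in $P$ of vertices and edges map isomorphically onto the corresponding stabilizers in $F\times F$. This gives (1). The group $M$ is a normal subgroup of $P$ that acts freely on $X$, and $P$ acts on $M$ through $F\times F$.

\smallskip

Let $F=\langle F_a,F_b\rangle$. Lift the path with edges $(a,a)$, $(a,b)$, $(b,b)$ to a path $\varepsilon,\mu,\varepsilon'$ in $X$, with inner vertices $x$ and $x'$. Let $S$ and $S'$ be the stabilizers of $\varepsilon$ and $\varepsilon'$. We have
\[
S\simeq F_a\times F_a,\qquad P_x\simeq F_a\times F,\qquad P_{x'}\simeq F\times F_b,\qquad S'\simeq F_b\times F_b .
\]
The factor $1\times F_b$ of $S'$ fixes the star of $x'$, so it lies in $P_x$, and together with $S$ it generates $P_x$. In the same way the factor $F_a\times1$ of $S$ and the group $S'$ generate $P_{x'}$. As $X$ is connected, we get $P=\langle P_x,P_{x'}\rangle=\langle S,S'\rangle$.

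Let $\Sigma\subset S$ consist of the elements with image outside $F_b\times F_b$, and $\Sigma'\subset S'$ of those with image outside $F_a\times F_a$. These are complements of proper subgroups, so they generate. This gives (2). Choose $\sigma\in\Sigma$ in the factor $F_a\times1$ and $\sigma'\in\Sigma'$ in the factor $1\times F_b$. They lie in the two factors of $P_\mu\simeq F_a\times F_b$, which gives (3).

\smallskip

View $M$ as the space of functions $\Omega\times\Omega\to\bF_r$ with vanishing row and column sums. Put $c_\omega=d\cdot\delta_\omega-1\in\bF_r^\Omega$. Since $d\geq3$, no two of the $c_\omega$ are proportional. So $c=c_a\otimes c_a$ and $c'=c_b\otimes c_b$ are elements of $M$ with stabilizers exactly $F_a\times F_a$ and $F_b\times F_b$. For $\lambda\in\bF_r$ the translates
\[
\varepsilon_\lambda=(\lambda c).\varepsilon\qquad\text{and}\qquad\varepsilon'_\lambda=(\lambda c').\varepsilon'
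\]
therefore have stabilizers $S$ and $S'$. An element of $\Pi$ fixes $x$, so it lies in $S$ if and only if it fixes $c$. Similarly it lies in $S'$ if and only if it fixes $c'$.

The commutator of two non-commuting elements of $N$ gives a cycle in $X$. Hence there is $L'\geq L$, independent of $r$, such that every edge of $X$ lies on an embedded cycle of length at most $L'$. The number of edges within distance $L'$ of a given edge is at most a constant $C$ independent of $r$.

If $gc\neq c$, then the distance between $g\varepsilon_\lambda$ and $\varepsilon_\lambda$ equals that between $(\lambda(gc-c)).g\varepsilon$ and $\varepsilon$. As $M$ acts freely, it exceeds $L'$ for all but $C$ values of $\lambda$. This applies to every $g\in\Sigma'\cup(\Pi\setminus S)$. Likewise, at most $C$ of the $\varepsilon_\lambda$ lie within distance $L'$ of any given edge. The same holds for the $\varepsilon'_\lambda$.

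For large $r$ we can therefore choose $n$ edges $\varepsilon_\lambda$ and $n$ edges $\varepsilon'_\lambda$, one after the other, such that (4) holds, their $\Pi$-orbits are distinct, and the edges of $O$ have mutual distance greater than $L'$. Each edge of $O$ then lies on a cycle containing no other edge of $O$. So $X\setminus O$ is connected.
\end{proof}

\subsection{The lattice}\label{sec:lattice}
Fix admissible groups $F_1,F_2$ and $R\geq1$. Apply Proposition~\ref{prop:graph} to $F_i$, with $L=3R$ and $n$ large, and give all resulting objects the index $i$. Orient the edges of $D_i\cup D'_i$ and label them as follows, so that every element of the indicated set occurs:
\[
\begin{array}{l|cccc}
\text{edges in}&D_1&D_2'&D_1'&D_2\\ \hline
\text{have labels in}&\Sigma_2&\Sigma_1&\Sigma_2'&\Sigma_1'\\
\text{which move the edges in}&D_2'&D_1'&D_2&D_1\\
\text{and fix the edges in}&D_2&D_1&D_2'&D_1'
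\end{array}
\]
All other edges are unmarked. The table shows that for marked $f$ and $e$ one of the two labels fixes the other edge, while the remaining label moves by more than $3R$. In particular \eqref{eq:star} holds. Note also that each $\Pi_i$-orbit in $O_i$ has at least two edges, of which exactly one is marked.

Since $X_2\setminus O_2$ is connected and the labels generate $P_1$, we have:
\begin{equation}\label{eq:onto}
\text{any two vertices of $X_2$ are joined by a path $b$ with prescribed $\alpha(b)\in P_1$.}
\end{equation}
Hence the twisted product $Z$ is connected. From now on $\Lambda=\pi_1(Z)$ denotes this lattice. Shifting the table cyclically by one column exchanges the two factors, so whatever we prove for $T_{d_1}$ holds for $T_{d_2}$ as well.

\section{Geometry of the lattice}\label{sec:geometry}

\subsection{The injectivity radius}

\begin{prop}\label{prop:systole}
Every non-trivial element of $\Lambda$ moves every vertex of $T_{d_1}\times T_{d_2}$ by more than $R$.
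\end{prop}
\begin{proof}
Otherwise $Z$ contains a non-empty closed path of length at most $R$ that consists of a reduced horizontal path followed by a reduced vertical path. Their shadows $a$ and $b$ satisfy
\[
\alpha(b)\,t(a)=o(a)\qquad\text{and}\qquad\beta(a)\,t(b)=o(b),
\]
and each contains at most one marked edge.

If $b$ contains none, then $a$ is closed, hence empty by the girth condition. Then $b$ is closed and empty as well, a contradiction. By symmetry we may assume that $a$ contains a marked edge $f$ and $b$ a marked edge $e$. Then $\alpha_e=\alpha(b)$ moves $t(a)$ by at most $R$, and so moves $f$ by at most $3R$. Similarly $\beta_f$ moves $e$ by at most $3R$. This contradicts the table in Section~\S\ref{sec:lattice}.
\end{proof}

\subsection{The projections are flexible}
Unmarked horizontal and vertical paths do not affect each other under transport. We will move an arbitrary segment into a position where only its last edge is marked.

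Call reduced paths $f_1\cdots f_k$ and $u_1\cdots u_k$ in $X_1$ \textbf{similar} if each $u_j$ lies in the $P_1$-orbit of $f_j$, and each pair $(u_j,u_{j+1})$ lies in the $P_1$-orbit of $(f_j,f_{j+1})$. By \eqref{eq:rows} the similarity class of the image $p_v(I)$ of a segment $I\subset T_{d_1}$ does not depend on $v$. Fix an edge $f^*\in D_1$ with label $\sigma_2$.

\begin{lem}\label{lem:model}
Every non-empty reduced path in $X_1$ is similar to a path whose last edge is $f^*$ or its reverse, and whose other edges are unmarked.
\end{lem}
\begin{proof}
We construct $u_k,u_{k-1},\dots$ in this order. The last edge can be chosen as required because $P_1$ is transitive on unoriented edges. Given $u_{j+1}$, the possible choices for $u_j$ form an orbit of a point stabilizer of $F_1$ on the remaining points. There are at least two of them, since the point stabilizers are distinct. At most one edge at any vertex is marked, so we can choose $u_j$ unmarked.
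\end{proof}

\begin{prop}\label{prop:flexible}
Both projections of $\Lambda$ are flexible.
\end{prop}
\begin{proof}
Along with $(\mathrm{Fl}_k)$ for the action on $T_{d_1}$ we consider the following statement.
\begin{enumerate}
\item[$(\mathrm{Tr}_k)$] For every segment $I\subset T_{d_1}$ of length $k$, the paths $p_v(I)$ exhaust a similarity class.
\end{enumerate}
Statement $(\mathrm{Tr}_1)$ follows from \eqref{eq:rows} and \eqref{eq:onto}. It remains to prove two implications.

\smallskip

\emph{$(\mathrm{Tr}_k)$ implies $(\mathrm{Fl}_k)$.} Let $I$ have vertices $\xi_0,\dots,\xi_k$. Choose $v$ such that $p_v(I)$ is a path as in Lemma~\ref{lem:model}. The stabilizer $S_1=\langle\Sigma_1\rangle$ of $f^*$ induces a full point stabilizer of $F_1$ at either end of $f^*$. So it suffices to realize at $\xi_k$ the permutation given by an element $g\in\Sigma_1$.

Choose $e\in D_2'$ with label $g$. As $X_2\setminus O_2$ is connected, there is a vertical path from $(\xi_k,v)$ to some $(\xi_k,v')$ whose shadow $b$ is closed and meets $O_2$ only in a single passage through $e$. Then $\alpha(b)=g$.

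Transport this path backwards along $I$. All labels on $b$ fix $f^*$, so at $\xi_{k-1}$ the shadow is $b_0=\sigma_2^{\pm1}b$. The element $\sigma_2\in\Pi_2$ preserves $X_2\setminus O_2$ and moves $e$ within its $\Pi_2$-orbit. Hence $b_0$ contains no marked edge. The other edges of $p_v(I)$ are unmarked too, so the shadow is $b_0$ at each of $\xi_0,\dots,\xi_{k-1}$. By \eqref{eq:rows},
\[
p_{v'}=p_v\ \text{ on } E(\xi_0),\dots,E(\xi_{k-1}),\qquad\text{and}\qquad p_{v'}=g\circ p_v\ \text{ on } E(\xi_k).
\]
Since $b_0$ is closed and $\alpha(b_0)=1$, the vertices $(\xi_0,v)$ and $(\xi_0,v')$ have the same image in $Z$. So some $\gamma\in\Lambda$ fixes $\xi_0$ and satisfies $p_v\circ\gamma=p_{v'}$. As $p_v$ is a covering map, $\gamma$ fixes $E(\xi_0),\dots,E(\xi_{k-1})$ pointwise and acts on $E(\xi_k)$ by $g$.

\smallskip

\emph{$(\mathrm{Tr}_k)$ and $(\mathrm{Fl}_k)$ imply $(\mathrm{Tr}_{k+1})$.} Let $J$ be a segment of length $k+1$ with initial segment $I$ of length $k$. Let $u_1\cdots u_{k+1}$ be similar to the images of $J$. Choose $v$ with $p_v(I)=u_1\cdots u_k$. The last edge of $p_v(J)$ is mapped to $u_{k+1}$ by an element of $P_1$ fixing $u_k$. By $(\mathrm{Fl}_k)$ the corresponding permutation is realized by some $\gamma\in\Lambda$ fixing $I$. Then $p_{\gamma^{-1}v}(J)=p_v(\gamma J)=u_1\cdots u_{k+1}$.
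\end{proof}

\section{Group theory of the lattice}\label{sec:group}

\subsection{A subgroup that is not residually finite}

\begin{prop}\label{prop:nonRF}
The group $\Lambda$ is not residually finite.
\end{prop}
\begin{proof}
Choose edges
\[
f_1\in D_1,\quad f_2\in D_1',\quad e_1\in D_2',\quad e_2\in D_2\qquad\text{with labels}\qquad\sigma_2,\quad\sigma_2',\quad\sigma_1,\quad\sigma_1',
\]
and consider the subgraphs
\[
X_1'=(X_1\setminus O_1)\cup\Pi_1f_1\cup\Pi_1f_2,\qquad X_2'=(X_2\setminus O_2)\cup\Pi_2e_1\cup\Pi_2e_2 .
\]
The graph $X_i'$ is connected and $\Pi_i$-invariant. The labels on $X_1'$ lie in $\Pi_2$, and those on $X_2'$ lie in $\Pi_1$.

Let $x$ and $y$ be vertices fixed by $\Pi_1$ and $\Pi_2$. Loops at $x$ in $X_1'$ and at $y$ in $X_2'$ are shadows of loops at $(x,y)$ in $Z$. So the non-abelian free groups $A=\pi_1(X_1',x)$ and $B=\pi_1(X_2',y)$ embed in $\Lambda$, with $A\cap B=1$. Filling in rectangles shows that $H=AB$ is a subgroup, and that the action \eqref{eq:rectangle} of $B$ on $A$ is given by transport. Its orbits are finite because transport preserves length. We verify the remaining assumptions of Lemma~\ref{lem:nonRF}.

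\smallskip

All valencies in $X_1\setminus O_1$ are at least $2$, so this graph contains a non-trivial loop $n\in A$. Its $\Pi_1$-translates are unmarked. Thus transport along $b\in B$ turns $n$ into $\alpha(b)n$ and leaves $b$ unchanged. Therefore $n$ commutes with all $b\in B$ with $\alpha(b)=1$, which is assumption (ii).

\smallskip

The \emph{trace} of a path in $X_i'$ is the sequence of its oriented edges that lie in $O_i$. Edges outside $O_i$ are unmarked and remain outside $O_i$ under transport. So by \eqref{eq:transport} the group $B$ acts on the traces of loops in $X_1'$, and a loop $b$ acts through its own trace. In particular $B$ acts on the sets
\[
\Phi_k=\Pi_1f_1\times\Pi_1f_2\times\Pi_1f_1\times\cdots\qquad(k\text{ factors}),
\]
compatibly with the projections $\Phi_{k+1}\to\Phi_k$. Note that $\Pi_1f_1=\langle\sigma_1'\rangle f_1$ and $\Pi_1f_2=\langle\sigma_1\rangle f_2$. Every sequence of edges of $X_i'\cap O_i$ is the trace of a loop, as $X_i\setminus O_i$ is connected.

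We claim that $B$ is transitive on $\Phi_k$. For $k=1$ a loop with trace $e_2$ acts by $\sigma_1'$, hence transitively. Assume the claim for an odd $k$. Choose $\varphi\in\Phi_k$ with last entry $f_1$ and all other entries unmarked. Let $b$ be a loop whose trace is the unmarked edge $\sigma_2^{-1}e_1$. In \eqref{eq:transport} this edge leaves all entries of $\varphi$ unchanged, and it becomes $e_1$ after passing $f_1$. It then acts on the next entry by $\sigma_1$. So $\langle b\rangle$ fixes $\varphi$ and is transitive on the fibre of $\Phi_{k+1}$ over $\varphi$, which proves the claim for $k+1$. For even $k$ we use $f_2$ and $(\sigma_2')^{-1}e_2$ instead.

Loops with different traces in $\Phi_k$ are different elements of $A$, as we see by collapsing $X_1\setminus O_1$ to a point. Hence $B$ has an orbit on $A$ of size at least $\#\Phi_k\geq2^k$. This is assumption (i), so $H$ is not residually finite, and neither is $\Lambda$.
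\end{proof}

\subsection{Simplicity}

\begin{thm}\label{thm:simple}
The lattice $\Lambda$ of Section~\S\ref{sec:lattice} has a simple subgroup $\Gamma$ of finite index with the following properties.
\begin{enumerate}
\item[(1)] $\Gamma$ is a torsion free cocompact lattice in $U(F_1)^+\times U(F_2)^+$.
\item[(2)] Its projections are flexible. In particular its local action at every vertex of $T_{d_i}$ is $F_i$.
\item[(3)] Its non-trivial elements move every vertex of $T_{d_1}\times T_{d_2}$ by more than $R$.
\end{enumerate}
As $R$ varies, these groups fall into infinitely many commensurability classes.
\end{thm}
\begin{proof}
By Propositions~\ref{prop:flexible} and~\ref{prop:nonRF} we may apply Proposition~\ref{prop:criterion}. This gives $\Gamma$ together with (1) and (2). Assertion (3) is Proposition~\ref{prop:systole}.

If $\Gamma$ has $N$ orbits of vertices, its Euler characteristic is $N(d_1-2)(d_2-2)/4$. By (3) this tends to infinity with $R$. Commensurable infinite simple groups are isomorphic, so the last assertion follows.
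\end{proof}

\subsection{Dense projections}

\begin{thm}\label{thm:dense}
For admissible $F_1,F_2$ the following are equivalent.
\begin{enumerate}
\item[(a)] The point stabilizers of $F_1$ and $F_2$ are perfect.
\item[(b)] $U(F_1)^+\times U(F_2)^+$ contains a simple cocompact lattice with dense projections.
\item[(c)] $U(F_1)^+\times U(F_2)^+$ contains a cocompact lattice with dense projections.
\end{enumerate}
\end{thm}
\begin{proof}
Theorem~\ref{thm:simple} and Lemma~\ref{lem:perfect} show that (a) implies (b), and (b) clearly implies (c).

That (c) implies (a) is the known obstruction of \cite{bmz}, which we recall. The stabilizer in the lattice of a vertex $\xi$ of one tree is a cocompact lattice for the other tree, hence finitely generated. It is dense in $U(F)^+_\xi$, where $F$ is the corresponding $F_i$. But $U(F)^+_\xi$ is an iterated wreath product $\cdots\wr F_a\wr F_a\wr F$. It maps continuously onto every finite power of $F_a/[F_a,F_a]$, so this quotient must be trivial.
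\end{proof}

\section{Construction of non-smoothable surfaces}\label{sec:surface}

\subsection{The surface}
Let $k$ be a field, and let $F\subseteq\PGL_2(k)$ act as an admissible group on a set $\Omega\subseteq\bP^1(k)$ of $d$ points. Let $\Gamma$ be a lattice as in Theorem~\ref{thm:simple} for $F_1=F_2=F$ and $R\geq4$.

For $i=1,2$ take one copy of $\bP^1_k$ for each vertex $\xi$ of the $i$-th tree, and identify $E(\xi)$ with $\Omega$ by a bijection from the $F$-structure. Gluing along the edges gives a nodal curve $Y_i$, locally of finite type, with dual graph $T_d$. Since $F\subseteq\PGL_2(k)$ and $d\geq3$, the action of $U(F)^+$ on the tree lifts uniquely to $Y_i$.

By Theorem~\ref{thm:simple}\,(3) every point of $Y_1\times Y_2$ has a Zariski neighbourhood disjoint from all its other $\Gamma$-translates. We can thus form the proper surface
\[
W=\Gamma\backslash(Y_1\times Y_2).
\]
It has one component $\bP^1\times\bP^1$ for each of the $N$ orbits of vertices of $\Gamma$. For $\Omega=\bP^1(\bF_q)$ it has the same cover $Y_1\times Y_2$ as the special fibres in \cite[\S7]{sv}.

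\subsection{Invariants and deformations}
A \textbf{smoothing} of $W$ is a flat proper scheme over a discrete valuation ring whose generic fibre is smooth and whose special fibre is a base change of $W$.

\begin{thm}\label{thm:surface}
The surface $W$ has the following properties.
\begin{enumerate}
\item[(1)] It is projective and Gorenstein with ample canonical sheaf, and $K_W^2=8\chi(\dO_W)=2N(d-2)^2$.
\item[(2)] Its geometric \'etale fundamental group is trivial. If $k=\bC$, then $\pi_1(W(\bC))\simeq\Gamma$.
\item[(3)] It has no smoothing.
\end{enumerate}
\end{thm}
\begin{proof}
(1) Locally $W$ is a product of nodal curves, so it is Gorenstein. Its canonical sheaf restricts to the ample sheaf $\dO(d-2,d-2)$ on each component. This gives projectivity and the value of $K_W^2$. As in \cite[\S7]{sv}, the tensor product of the normalization sequences of $Y_1$ and $Y_2$ resolves $\dO_W$ by the structure sheaves of $N$ quadrics, $Nd$ lines and $Nd^2/4$ points. Hence $\chi(\dO_W)=N(d-2)^2/4$.

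\smallskip

(2) The components of $Y_1\times Y_2$ are geometrically simply connected, their non-empty intersections are geometrically connected, and they meet according to the contractible complex $T_d\times T_d$. So over $\bar k$ every finite \'etale cover of $Y_1\times Y_2$ is trivial, and over $\bC$ so is every topological cover. Covers of $W$ therefore correspond to $\Gamma$-sets, and $\Gamma$ acts trivially on every finite set.

\smallskip

(3) Let $\cW$ be a smoothing over $\fo$. We may assume that $\fo$ is complete with algebraically closed residue field, which we again call $k$. Let $\pi$ be a uniformizer and $K$ the field of fractions. The Zariski cover $Y_1\times Y_2\to W$ lifts to a cover $\cY$ of the formal completion of $\cW$, with an action of $\Gamma$.

We first show that $\cY$ is a product, by the usual argument for deformations of products, compare \cite{vanopstall}. As the dual graphs are trees, the normalization sequence shows $\pr_{i*}\dO=\dO_{Y_i}$ and $\mathrm R^1\pr_{i*}\dO=0$ for the two projections of $Y_1\times Y_2$. By induction on $m$ the sheaves $\pr_{i*}(\dO_\cY/\pi^m)$ define compatible flat deformations of $Y_i$. We obtain flat formal schemes $\cY_i$ over $\fo$ with an action of $\Gamma$. The map $\cY\to\cY_1\times_\fo\cY_2$ is an isomorphism modulo $\pi$, hence an isomorphism by flatness.

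Next we attach a projective line to $\cY_1$, in the manner of Mumford \cite{mumford}. For a vertex $\xi$ consider the line bundle on $Y_1$ of degree $1$ on the component $\xi$ and of degree $0$ on all others. It has no higher cohomology, and neither has $\dO_{Y_1}$. So it lifts to a line bundle $\cL_\xi$ on $\cY_1$, uniquely up to isomorphism, and $\rH^0(\cL_\xi)$ is free of rank $2$. This gives a canonical map from $\cY_1$ to the completion of a projective line $Q_\xi$ over $\fo$.

For adjacent vertices $\xi,\eta$ the map $\rH^0(\cL_\xi)\otimes\rH^0(\cL_\eta)\to\rH^0(\cL_\xi\otimes\cL_\eta)$ is a surjection from a free module of rank $4$ onto one of rank $3$, as we see modulo $\pi$. Its kernel defines a flat curve $C\subset Q_\xi\times Q_\eta$, with equation $uv=c$ in suitable coordinates, where $c\in\pi\fo$. Near the node between $\xi$ and $\eta$, the map from $\cY_1$ to the completion of $C$ is an isomorphism, again by flatness.

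If $c=0$, then $\cW$ has a completed local ring $\fo[[u,v,w]]/(uv)$. This is impossible: $\cW$ has smooth generic fibre and reduced special fibre, so it is normal, and it is excellent. Hence $c\neq0$, and $C_K$ is the graph of an isomorphism $Q_{\xi,K}\simeq Q_{\eta,K}$.

Since $T_d$ is a tree, these isomorphisms identify all the $Q_{\xi,K}$ with a single projective line. The construction is canonical, so we obtain a homomorphism
\[
\Gamma\to\PGL_2(K).
\]
It is non-trivial, because the stabilizer of $\xi$ acts on the special fibre of $Q_\xi$ as $F$. As $\Gamma$ is simple, it is injective. But finitely generated linear groups are residually finite by Malcev's theorem, a contradiction.
\end{proof}

Since $N$ tends to infinity with $R$, this proves Theorem~\ref{thm:C}.

\end{document}
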